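\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\sumb}{\sideset{}{^\flat}\sum}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Hh}{\mathbb H}
\newcommand{\bn}{\mathbf n}
\newcommand{\ba}{\mathbf a}
\newcommand{\Gt}{\widetilde G}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}

\begin{document}
\title{The third moment of Fourier coefficients of half-integral weight cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that the third moment of the Fourier coefficients of a half-integral weight Hecke cusp form of level four cancels, with a power saving. The same holds for the product of the coefficients of three such forms, holomorphic or Maass. It follows that the positive and the negative coefficients each carry half of the absolute third moment, and that the normalized Weyl sums of Hecke--Maass cusp forms over Heegner points and closed geodesics have vanishing third moments.
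\end{abstract}

\maketitle

\section{Introduction}
The Fourier coefficients of cusp forms of half-integral weight govern the distribution of Heegner points and closed geodesics \cite{Du}. Their absolute values are expressed by central values of $L$-functions. Their signs are not, and are much less well understood.

Let
$$F(z)=\sum_{n\ge1}c(n)n^{\frac k2-\frac14}e(nz)$$
be a Hecke eigenform with real coefficients in Kohnen's plus space of cusp forms of weight $k+\frac12$ for $\Gamma_0(4)$, and let $f$ be its Shimura lift. We call $n$ \emph{fundamental} if $d=(-1)^kn$ is a fundamental discriminant, and we write $\sumb$ for a sum over such $n$. For these $n$, the formula of Kohnen and Zagier \cite{KZ} shows that $c(n)^2$ is a constant multiple of $L(\frac12,f\otimes\chi_d)$. Consider the moments
$$M_j(X)=\sumb_{n\le X}c(n)^j.$$

The even moments are thus moments of $L$-functions. An asymptotic for $M_2(X)$, which has order $X$, is classical. An asymptotic for $M_4(X)$, of order $X\log X$, was obtained for the discriminants $8d$ by Soundararajan and Young \cite{SY} on GRH, and unconditionally by Li \cite{Li}.

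The odd moments are expected to be small. Bruinier and Kohnen \cite{BK} asked whether the signs of the coefficients are equidistributed, and the computations of Inam, Demirkol \"Ozkaya, Tercan and Wiese \cite{IDTW} suggest that the whole distribution is symmetric about the origin. Cancellation in the first moment comes from the functional equations of $F$ and its twists, and it underlies the results on sign changes of Hulse, K{\i}ral, Kuan and Lim \cite{HKKL} and of Lester and Radziwi\l\l{} \cite{LR}.

To our knowledge, no cancellation has been shown in $M_3(X)$. The analogous problem in integral weight is solved by Garrett's triple product $L$-function \cite{Ga}. For Eisenstein series of half-integral weight the analogue is the cubic moment of quadratic Dirichlet $L$-functions, evaluated by Soundararajan \cite{So} and refined in \cite{DGH}, \cite{Yo} and \cite{DW}. Those works expand the coefficients in quadratic characters, and no such expansion is available for $c(n)$. Taking absolute values cannot give even $M_3(X)=o(X)$, since $\sumb_{n\le X}|c(n)|^3\gg X$.

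We shall obtain a power saving. The proof applies equally to Hecke--Maass cusp forms of weight $\frac12$ in the plus space,
$$F(z)=\sum_{n\neq0}\frac{c(n)}{|n|^{1/2}}W_{\frac14\operatorname{sgn}n,\frac{it}2}(4\pi|n|y)e(nx),$$
whose Shimura lift $f$ is a Maass cusp form for $SL_2(\Z)$ with eigenvalue $\frac14+t^2$. For these we put $k=0$. By an \emph{eigenform} we mean a form of either kind with real coefficients.

\begin{thm}\label{thm:main}
Let $F_1,F_2,F_3$ be eigenforms of the same weight, not necessarily distinct, with coefficients $c_1,c_2,c_3$. Let $V$ be a smooth function compactly supported in $\R\setminus\{0\}$, and let $\beta$ be a rational number with denominator $D$. Then
$$\sumb_n c_1(n)c_2(n)c_3(n)e(n\beta)V\Big(\frac nX\Big)\ll D^2X^{1-\frac3{244}+\epsilon},$$
where the implied constant depends only on the forms, $V$ and $\epsilon$.
\end{thm}

\begin{cor}\label{cor:sharp}
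There is an absolute constant $\delta>0$ such that, for either choice of sign,
$$\sumb_{0<\pm n\le X}c_1(n)c_2(n)c_3(n)\ll X^{1-\delta}\qquad\text{and}\qquad\sum_{0<\pm n\le X}c_1(n)c_2(n)c_3(n)\ll X^{1-\delta}.$$
In particular, for a single eigenform,
$$\sumb_{\substack{|n|\le X\\ c(n)>0}}c(n)^3=\Big(\frac12+O(X^{-\delta})\Big)\sumb_{|n|\le X}|c(n)|^3.$$
\end{cor}

For a Hecke--Maass cusp form $f$ on $SL_2(\Z)\backslash\Hh$ and a fundamental discriminant $d\ne1$, let $|d|^{1/4}\mu_d(f)$ be the sum of $f$ over the Heegner points of discriminant $d$, with the usual weights, if $d<0$. If $d>0$, let it be the sum of the integrals of $f$ over the closed geodesics of discriminant $d$. The variance in the second case was determined by Luo, Rudnick and Sarnak \cite{LRS}. We can treat the next moment.

\begin{cor}\label{cor:weyl}
For any three Hecke--Maass cusp forms $f_1,f_2,f_3$ for $SL_2(\Z)$ and either sign,
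$$\sum_{\substack{1<\pm d\le X\\ d\ \mathrm{fundamental}}}\mu_d(f_1)\mu_d(f_2)\mu_d(f_3)\ll X^{1-\delta}.$$
\end{cor}

\begin{rem}
We do not determine the true size of $M_3(X)$. The secondary term in the Eisenstein case \cite{DW} suggests that the right exponent in Theorem \ref{thm:main} is in general $\frac34$. Nor do we prove the equidistribution of signs: Corollary \ref{cor:sharp} gives it only with the weights $|c(n)|^3$.
\end{rem}

\subsection{A sketch of the proof}
We separate $c_1(n)c_2(n)$ from $c_3(n')$ and replace the condition $n=n'$ by the congruence $n\equiv n'\pmod p$, averaged over primes $p$ slightly larger than $X^{1/2}$. This is a simple form of Jutila's circle method \cite{Ju}. The modularity of $F_3$ shortens the sum over $n'$ to very few terms $r$, and we are left with sums like
\begin{equation}\label{eqn:sketch}
\sum_{n\asymp X}c_1(n)c_2(n)T(n,r;p),\qquad T(n,r;p)=\sum_{a\bmod p}\leg ape\Big(\frac{na+r\bar a}p\Big).
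\end{equation}
Here $X$ is about $p^2$. The trivial bound is about $p^{5/2}$, and we need $p^{2-\delta}$. Expanding the Sali\'e sum in Dirichlet characters and assuming square root cancellation for each of them would give only $p^2$.

Instead, we write \eqref{eqn:sketch} as the integral of $F_1(p^2z)\overline{F_2(z)}$ against an incomplete Eisenstein series. By Poisson summation, this particular series is a combination of products $\theta(p^2z)\overline{\theta'(z)}$ of unary theta functions of small level. After regrouping the four factors, the integral is a matrix coefficient of the Hecke operator at $p^2$ between $F_1\theta$ and $F_2\theta'$, which have integral weight. Bounds towards the Ramanujan conjecture then give about $p^{3/2+7/32}$, which suffices.

The regrouping of a fourfold product is the device of Michel and Venkatesh \cite{MV}. Its use with two theta functions, whose product is expanded in Eisenstein series, is due to Nelson \cite{Ne1,Ne2} in his work on quantum variance. We use it in the opposite direction, to estimate the Eisenstein side.

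\section{Notation and preliminary lemmas}
Implied constants may depend on the forms, on $\epsilon$ and on fixed smooth weights. We put $\vartheta=7/64$.

\begin{lem}\label{lem:size}
Let $F$ be an eigenform, and let $\lambda$ denote the normalized Hecke eigenvalues of its Shimura lift. The coefficients of $F$ are supported on the integers $n\ell^2$ with $n$ fundamental, and with $d=(-1)^kn$ we have
\begin{equation}\label{eqn:hecke}
c(n\ell^2)=c(n)\sum_{h\mid\ell}\frac{\mu(h)\chi_d(h)}{\sqrt h}\lambda(\ell/h).
\end{equation}
Moreover, if $\Lambda(\ell)=\sum_{h\mid\ell}|\lambda(h)|$, then
$$\sum_{\ell\le X}\Lambda(\ell)^4\ll X^{1+\epsilon}\qquad\text{and}\qquad\sum_{|n|\le X}c(n)^4\ll X^{1+\epsilon}.$$
\end{lem}

\begin{proof}
The relation \eqref{eqn:hecke} is the Shimura correspondence, where $d=1$ counts as fundamental; see \cite{KZ} and \cite{DIT}. The bound for $\Lambda$ follows from Rankin--Selberg theory for the symmetric square of $f$. For fundamental $n$ we have $c(n)^2\ll L(\frac12,f\otimes\chi_d)$, by \cite{KZ} and \cite{BM}. The approximate functional equation and Heath-Brown's quadratic large sieve \cite{HB} give $\sum_{|d|\le X}L(\frac12,f\otimes\chi_d)^2\ll X^{1+\epsilon}$. The last assertion follows since $|c(n\ell^2)|\le|c(n)|\Lambda(\ell)$.
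\end{proof}

Let $G=SL_2(\R)$. Let $\Gt$ be the group of pairs $(g,j)$, where $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in G$ and $j$ is a holomorphic square root of $cz+d$, with the law $(g,j)(g',j')=(gg',j(g'z)j'(z))$. We lift
$$\bn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad\bn^-(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad\ba(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}$$
to $\Gt$ using the principal square root. We lift $\Gamma=\Gamma_1(4)$ and its subgroups using the theta multiplier $\leg cd(cz+d)^{1/2}$, with the conventions of \cite{Sh}. A function on $\Gt$ is \emph{genuine} if it changes sign when $j$ is replaced by $-j$.

Each $F_i$ corresponds in the usual way to a genuine cusp form $\phi_i$ on $\Gamma\backslash\Gt$, with
\begin{equation}\label{eqn:fourier}
\phi_i(\bn(x)\ba(y))=\sum_{n\ne0}\frac{c_i(n)}{|n|^{1/2}}W_i(ny)e(nx).
\end{equation}
Here $W_i$ is real and $W_i(y)\ll|y|^{1/2}e^{-|y|}$. It is real analytic and not identically zero on each half line, except that it vanishes for $y<0$ when $F_i$ is holomorphic. The function $\phi_i$ and all its right derivatives are bounded, and they decay exponentially in the cusps.

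\begin{lem}\label{lem:matrix}
Let $p\equiv1\pmod4$ be a prime not dividing $D$, let $N=4D^2$, and let $\beta\in D^{-1}\Z$ with $\beta\ge0$. Suppose that $0<a,j<p$ and $Naj\equiv-1\pmod p$. Then for every genuine function $\phi$ on $\Gamma\backslash\Gt$,
$$\phi\Big(\bn\Big(\frac ap+\beta\Big)g\Big)=\leg ap\phi\Big(\bn(p^2\beta)\,\bn^-\Big(-\frac{Nj}p\Big)\ba(p^2)g\Big).$$
\end{lem}

\begin{proof}
Put $d=(1+Naj)/p+Nj\beta$. In $G$ we have
$$\bn(p^2\beta)\,\bn^-\Big(-\frac{Nj}p\Big)\ba(p^2)\,\bn\Big(-\frac ap-\beta\Big)=\begin{pmatrix}p-p^2Nj\beta&-a+pNaj\beta+p^2Nj\beta^2\\-Nj&d\end{pmatrix}.$$
This matrix lies in $\Gamma$, and the product of the four lifts carries the principal square root. Now $d>0$, $d\equiv1\pmod 4$ and $pd\equiv1\pmod{4j}$. Since $N$ is a square, the multiplier is
$$\leg{-Nj}d=\leg jd=\leg jp=\leg ap.\qedhere$$
\end{proof}

For real $m\neq0$, let $\omega_m$ be the Weil representation of $\Gt$ on the Schwartz space $\mathcal S(\R)$ for which
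$$\omega_m(\bn(b))h(x)=e\Big(-\frac{bx^2}{4m}\Big)h(x),\qquad\omega_m(\ba(y))h(x)=y^{1/4}h(y^{1/2}x).$$
Means and $L^2$ norms on quotients of $G$ are always taken with respect to the invariant probability measure.

\begin{lem}\label{lem:theta}
Let $r\ne0$ and $N\ge1$ be integers, and put $m=r/N$ and $M=4|r|N$. For $h\in\mathcal S(\R)$ and a function $\alpha$ on $N^{-1}\Z/2r\Z$, let
$$\theta(g)=\sum_{x\in N^{-1}\Z}\alpha(x)\,\omega_m(g)h(x).$$
Then $\theta$ is a genuine function on $\Gamma(M)\backslash\Gt$, the product $\phi_1\theta$ has mean zero on $\Gamma(M)\backslash G$, and
$$\|\theta\|_2^2\le|r|^{-1}\|\alpha\|^2\|h\|_2^2,\qquad\text{where }\ \|\alpha\|^2=\sum_{x\in N^{-1}\Z/2r\Z}|\alpha(x)|^2.$$
\end{lem}

\begin{proof}
These are the classical theta functions of index $|r|N$, whose invariance is well known; see \cite[\S2]{Sh}. They have moderate growth and Casimir eigenvalue $3/16$. The Casimir eigenvalue of $\phi_1$ is negative in the holomorphic case and exceeds $1/4$ in the Maass case. Hence $\phi_1$ is orthogonal to $\bar\theta$.

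In $\theta(\bn(b)\ba(y))$, only the terms $x$ and $-x$ share a frequency in $b$. The mean of $|\theta|^2$ over the closed horocycle of height $y$ is therefore at most
$$2y^{1/2}\sum_{x\in N^{-1}\Z}|\alpha(x)|^2|h(y^{1/2}x)|^2,$$
which tends to $|r|^{-1}\|\alpha\|^2\|h\|_2^2$ as $y\to0$. These horocycles equidistribute in $\Gamma(M)\backslash G$. Since $|\theta|^2$ is continuous and non-negative, its mean is at most this limit.
\end{proof}

\begin{lem}\label{lem:decay}
Let $p\nmid M$ be prime, and let $\Psi_1,\Psi_2\in L^2(\Gamma(M)\backslash G)$, where $\Psi_1$ has mean zero. Then the mean of $\Psi_1(\ba(p^2)g)\overline{\Psi_2(g)}$ over $(\Gamma(M)\cap\Gamma_0(p^2))\backslash G$ is
$$\ll p^{-1+2\vartheta}\|\Psi_1\|_2\|\Psi_2\|_2,$$
with an absolute implied constant.
\end{lem}

\begin{proof}
Up to a unitary diamond operator, this is a matrix coefficient of the Hecke operator which averages over the $p^2+p$ cosets attached to $\ba(p^2)$. On a representation with Satake parameters $\alpha_1,\alpha_2$ at $p$, that operator acts by a scalar $\ll p^{-1}\max|\alpha_i|^2$. On the orthogonal complement of the constants we have $|\alpha_i|\le p^\vartheta$. For cusp forms this is the theorem of Kim and Sarnak \cite{KiS}, and the continuous spectrum is tempered.
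\end{proof}

\section{Replacing the equality by a congruence}
Define
$$b(n)=\sum_{\substack{\ell^2\mid n\\ \ell\ge1\ \mathrm{odd}}}c_1(n/\ell^2)c_2(n/\ell^2).$$
Then $b(n)=c_1(n)c_2(n)$ for fundamental $n$. By Lemma \ref{lem:size} and Minkowski's inequality,
\begin{equation}\label{eqn:bsize}
\sum_{|n|\le X}b(n)^2\ll X^{1+\epsilon}.
\end{equation}
Theorem \ref{thm:main} will be deduced from the following estimate.

\begin{prop}\label{prop:M}
Let $V$ be as in Theorem \ref{thm:main} and let $\beta\in D^{-1}\Z$. Then
$$\M:=\sum_nb(n)c_3(n)e(n\beta)V\Big(\frac nX\Big)\ll D^{32/29}X^{55/58+\epsilon}.$$
\end{prop}

For a smooth function $w$ supported in $[\frac12,2]$, put
\begin{equation}\label{eqn:U}
U(x)=\frac1{|x|}\int_0^\infty W_1(xy)W_2(xy)w(y)\frac{dy}{y^2},
\end{equation}
so that $U(x)\ll e^{-|x|}$. The main input is a bound for sums of Sali\'e sums, which we prove in Sections \ref{sec:unfold} and \ref{sec:bound}.

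\begin{prop}\label{prop:salie}
Let $p\equiv1\pmod4$ be a prime with $X^{1/2+\epsilon}\le p\le X$, and put $R=p^2/X$. Let $N$ be a positive multiple of $4$, and let $r$ be an integer with $p\nmid rN$. Then
$$\sum_nb(n)U\Big(\frac nX\Big)T(n,r\overline N;p)\ll p^{3/2+2\vartheta}\Big(N+\frac{|r|}R\Big).$$
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:M}]
We may assume that $X$ is large and $\beta\ge0$. Set $P=X^{16/29}D^{-32/29}$, so that the claim reads $\M\ll X^{3/2+\epsilon}/P$. Trivially $\M\ll X^{1+\epsilon}$, so we may also assume that $P\ge X^{1/2+\epsilon}$.

On each half line that carries coefficients, choose $x_0$ with $W_1W_2W_3(x_0)\ne0$. If $w\ge0$ is non-zero and supported close to $1$, then $UW_3$ does not vanish on an interval $I$ around $x_0$. By a finite partition of unity and a rescaling of $X$, we may suppose that $V$ is supported in $I$. Write $V=UV_1$ and
$$B(\alpha)=\sum_nb(n)U\Big(\frac nX\Big)e(n\alpha),\qquad S(\alpha)=\sum_nc_3(n)V_1\Big(\frac nX\Big)e(n\alpha).$$
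Define $v\in\mathcal S(\R)$ by $\int v(x)e(xy)\,dx=|y|^{1/2}V_1(y)/W_3(y)$, and let
$$\phi(g)=\int_\R v(x)\phi_3(g\bn(x))\,dx.$$
This is a genuine cuspidal function on $\Gamma\backslash\Gt$, bounded together with all its right derivatives. By \eqref{eqn:fourier},
\begin{equation}\label{eqn:S}
S(\alpha)=X^{1/2}\phi(\bn(\alpha)\ba(1/X))\ll X^{1/2}.
\end{equation}

\subsection*{The off-diagonal terms}
Let $\mathcal C(h)=\int_0^1B(-\alpha)S(\alpha+\beta)e(h\alpha)\,d\alpha$, so that $\M=\mathcal C(0)$. By Parseval's identity, \eqref{eqn:bsize} and \eqref{eqn:S}, we have $\sum_h|\mathcal C(h)|^2\ll X^{2+\epsilon}$. The decay of $U$ makes the terms with $|h|>X^{1+\epsilon}$ negligible. For every prime $p$,
$$\frac1p\sum_{a\bmod p}B\Big(-\frac ap\Big)S\Big(\frac ap+\beta\Big)=\sum_{p\mid h}\mathcal C(h).$$

We average this over the primes $p\equiv1\pmod4$ in $(P,2P]$. An integer $h$ with $0<|h|\le X^{1+\epsilon}$ has $O(1)$ such divisors. By Cauchy--Schwarz, the terms $h\ne0$ therefore contribute $\ll X^{3/2+\epsilon}/P$. The term $a=0$ satisfies the same bound. Hence
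\begin{equation}\label{eqn:sampling}
\M\ll\frac{X^{3/2+\epsilon}}P+\max_p|\M_p|,\qquad\M_p=\frac1p\sum_{0<a<p}B\Big(-\frac ap\Big)S\Big(\frac ap+\beta\Big).
\end{equation}

\subsection*{The dual sum}
Fix $p$, and put $N=4D^2$ and $R=p^2/X$. Our assumptions give $p>D$ and $NR\ll X^{3/29}$. Consider
$$\psi(x)=\phi\big(\bn(p^2\beta)\bn^-(Nx)\ba(R)\big).$$
The element $\bn(p^2\beta)\bn^-(N)\bn(-p^2\beta)$ belongs to the lift of $\Gamma$, because its lower left entry $N$ is a positive square. Thus $\psi$ has period $1$, and it has mean zero by cuspidality.

Since $\bn^-(Nx)\ba(R)=\ba(R)\bn^-(NRx)$, we have $\psi^{(i)}\ll_i(NR)^i$. It follows that
\begin{equation}\label{eqn:gamma}
\psi(x)=\sum_{r\ne0}\gamma_re(rx),\qquad\sum_r|\gamma_r|^2\Big(1+\frac{|r|}{NR}\Big)^{2i}\ll_i1.
\end{equation}
By \eqref{eqn:S} and Lemma \ref{lem:matrix},
$$S\Big(\frac ap+\beta\Big)=X^{1/2}\leg ap\psi\Big(\frac{\overline{Na}}p\Big).$$
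Inserting \eqref{eqn:gamma} and replacing $a$ by $-a$, we obtain
$$\M_p=\frac{X^{1/2}}p\sum_{r\ne0}\gamma_r\sum_nb(n)U\Big(\frac nX\Big)T(n,-r\overline N;p).$$

The terms with $|r|\ge p$ contribute $O(1)$, by \eqref{eqn:gamma} with $i=10$ and the trivial bound for the inner sum. To the others we apply Proposition \ref{prop:salie}. By \eqref{eqn:gamma} and Cauchy--Schwarz, $\sum_r|\gamma_r|(N+|r|/R)\ll N^{3/2}R^{1/2}$. As $(XR)^{1/2}=p$, this gives
$$\M_p\ll N^{3/2}p^{3/2+2\vartheta}\ll D^3P^{55/32}=\frac{X^{3/2}}P.$$
The proposition now follows from \eqref{eqn:sampling}.
\end{proof}

\section{Unfolding the sum of Sali\'e sums}\label{sec:unfold}
We keep the notation of Proposition \ref{prop:salie}. Let $\Gamma'=\Gamma\cap\Gamma_0(p^2)$ and
$$\mathcal P(g)=\phi_1(\ba(p^2)g)\overline{\phi_2(g)}.$$
Conjugation by $\ba(p^2)$ divides the lower left entry of a matrix by $p^2$, so it preserves the multiplier on $\Gamma'$. Since the two forms have the same weight, $\mathcal P$ is a function on $\Gamma'\backslash\Hh$.

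Put $\Phi(\mathbf x)=w(X/|\mathbf x|^2)$ for $\mathbf x\in\R^2\setminus\{0\}$, with $\Phi(0)=0$, and define
\begin{equation}\label{eqn:E}
E(g)=\sum_{\substack{u\equiv0\ (4)\\ v\equiv1\ (4)}}e\Big(-\frac{r\overline Nuv}p\Big)\Phi\big((pu,v)g\big).
\end{equation}
Right multiplication by $\Gamma'$ permutes the vectors $(pu,v)$ and preserves $uv$ modulo $p$. Hence $E$ is also a function on $\Gamma'\backslash\Hh$, and we may form
$$\I=\int_{\Gamma'\backslash\Hh}\mathcal P(z)E(z)\frac{dx\,dy}{y^2}.$$

\begin{lem}\label{lem:unfold}
We have
$$\I=\sum_nb(n)U\Big(\frac nX\Big)T(n,r\overline N;p)+O(1).$$
\end{lem}

\begin{proof}
First consider the terms of \eqref{eqn:E} with $p\mid v$. They are indexed by non-zero vectors of length $\ll R^{-1/2}$ in the lattice $\Z^2g$. Let $Y$ be the height of $g$ in the standard fundamental domain for $SL_2(\Z)$. There are no such vectors unless $Y\gg R$, and then there are $O(Y^{1/2})$ of them. Since $\phi_1$ is bounded, $\phi_2$ decays exponentially in $Y$ and $R\ge X^{2\epsilon}$, these terms contribute $O(1)$.

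Each remaining vector is uniquely of the form $\ell\cdot(c,d)$. Here $\ell\in1+4\Z$ is prime to $p$, and $(c,d)\equiv(0,1)\pmod4$ is primitive with $p\mid c$. The matrices $\sigma_j=\bn^-(4pj)$, $0\le j<p$, represent $(\Gamma\cap\Gamma_0(p))/\Gamma'$. Therefore these $(c,d)$ fall into the $\Gamma'$-orbits of the vectors $(0,1)\sigma_j$, and the orbits are distinct because $cd/p\equiv4j\pmod p$ on the $j$th one. The stabilizer of $(0,1)\sigma_j$ in $\Gamma'$ is $\sigma_j^{-1}\bn(\Z)\sigma_j$. Unfolding gives
$$\I=\sum_{\substack{\ell\ge1\ \mathrm{odd}\\ p\nmid\ell}}\ \sum_{j=0}^{p-1}e\Big(-\frac{4r\overline Nj\ell^2}p\Big)\int_0^\infty\!\!\int_0^1\mathcal P\big(\sigma_j^{-1}\bn(x)\ba(y)\big)\,w\Big(\frac{Xy}{\ell^2}\Big)\frac{dx\,dy}{y^2}+O(1).$$

For $j=0$ the double integral equals
$$p\sum_nc_1(n)c_2(np^2)U(n\ell^2R).$$
By the decay of $U$, these terms contribute $O(1)$ in total.

For $j\ne0$, choose $0<a<p$ with $4aj\equiv-1\pmod p$. We have $\ba(p^2)\sigma_j^{-1}=\bn^-(-4j/p)\ba(p^2)$. Lemma \ref{lem:matrix} with $D=1$ and $\beta=0$ then gives
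$$\mathcal P(\sigma_j^{-1}g)=\leg ap\phi_1\big(\bn(a/p)g\big)\overline{\phi_2(g)}.$$
By \eqref{eqn:fourier} and \eqref{eqn:U}, the double integral is
$$\leg ap\sum_nc_1(n)c_2(n)e\Big(\frac{na}p\Big)U\Big(\frac{n\ell^2}X\Big).$$
Since $-4j\equiv\bar a\pmod p$, the sum over $j\neq0$ produces $T(n,r\overline N\ell^2;p)=T(n\ell^2,r\overline N;p)$.

Finally, we may restore the terms with $p\mid\ell$ at a cost of $O(1)$, because $|n|\ell^2/X\ge R$ for them. Grouping the terms according to $n\ell^2$ completes the proof.
\end{proof}

\section{Bounding the integral $\I$}\label{sec:bound}
In this section we put $m=r/N$ and write $\omega$ for $\omega_m$.

\begin{lem}\label{lem:split}
There are theta functions $\theta_i,\theta_i'$ of the kind in Lemma \ref{lem:theta} such that
$$E(g)=p^{1/2}\sum_i\theta_i(\ba(p^2)g)\overline{\theta_i'(g)}\qquad\text{and}\qquad\sum_i\|\theta_i\|_2\|\theta_i'\|_2\ll N+\frac{|r|}R.$$
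\end{lem}

\begin{proof}
By additive reciprocity,
$$E(g)=\sum_{u,v\in\Z}\eta(u,v)e\Big(-\frac{muv}p\Big)\Phi_g\Big(u,\frac vp\Big),\qquad\Phi_g(\mathbf x)=\Phi(p\,\mathbf xg).$$
Here $\eta(u,v)=e(r\bar puv/N)$ if $(u,v)\equiv(0,1)\pmod4$, and $\eta(u,v)=0$ otherwise. The function $\eta$ has period $N$ in each variable. Put
$$\widehat\eta(u,x)=\frac1N\sum_{v\bmod N}\eta(u,v)e(xv),\qquad\check\Phi_g(u,\xi)=\int_\R\Phi_g(u,s)e(-s\xi)\,ds.$$
Poisson summation in $v$ gives
\begin{equation}\label{eqn:poisson}
E(g)=p\sum_{u\in\Z}\ \sum_{x\in N^{-1}\Z}\widehat\eta(u,x)\,\check\Phi_g(u,px+mu).
\end{equation}

Now define
$$K_g(x,y)=\check\Phi_g\Big(\frac{y-x}{2m},\frac{y+x}2\Big),$$
and let $K$ be this kernel at the identity element. Under $\bn(b)$, the function $\check\Phi(u,\xi)$ is multiplied by $e(bu\xi)$, and $u\xi=(y^2-x^2)/4m$ in the new variables. The generator of $\bn^-$ acts by $\frac i{2\pi}\partial_u\partial_\xi=\frac{im}{2\pi}(\partial_y^2-\partial_x^2)$. This is the standard passage between two models of the Weil representation, and it shows that
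$$K_g=(\omega(g)\otimes\bar\omega(g))K.$$
Substituting $y=px+2mu$ in \eqref{eqn:poisson}, we find that
\begin{equation}\label{eqn:EK}
E(g)=p\sum_{x,y\in N^{-1}\Z}C(x,y)K_g(px,y),
\end{equation}
where $C(x,y)=\widehat\eta(u,x)$ if $u=(y-px)/2m$ is an integer, and $C(x,y)=0$ otherwise. It remains to separate the variables in $C$ and in $K$.

The function $C$ has period $2r$ in each variable, so it is a square matrix of size $2|r|N$. For given $x$, the relevant $y$ modulo $2r$ correspond to the integers $u$ modulo $N$. For each $u$, Parseval's identity gives $\sum_{x\in N^{-1}\Z/\Z}|\widehat\eta(u,x)|^2\le1$. Hence the squared Hilbert--Schmidt norm of $C$ is at most $2|r|N$. The singular value decomposition and Cauchy--Schwarz now give
\begin{equation}\label{eqn:C}
C(x,y)=\sum_l\alpha_l(x)\overline{\alpha_l'(y)},\qquad\sum_l\|\alpha_l\|\|\alpha_l'\|\le2|r|N.
\end{equation}

Next, $\Phi(p\mathbf x)=w(1/(R|\mathbf x|^2))$. Therefore
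$$K(x,y)=R^{-1/2}K_0\Big(\frac{y-x}{L_1},\frac{y+x}{L_2}\Big),\qquad L_1=\frac{2|m|}{R^{1/2}},\quad L_2=2R^{1/2},$$
where $K_0$ is a Schwartz function depending only on $w$. Let $\Delta=\min(L_1,L_2)$. We apply a smooth partition of unity at scale $\Delta$ in each of $x$ and $y$, and expand each piece in a double Fourier series.

Up to rapidly decaying tails there are $O(\max(L_1,L_2)/\Delta)$ pieces. Each is $R^{-1/2}$ times a rapidly convergent combination of products of two bounded functions supported on intervals of length $O(\Delta)$. We obtain an expansion, convergent in $\mathcal S(\R^2)$, of the form
\begin{equation}\label{eqn:K}
K(x,y)=\sum_jh_j(x)\overline{h_j'(y)},\qquad\sum_j\|h_j\|_2\|h_j'\|_2\ll\frac{\max(L_1,L_2)}{R^{1/2}}\ll1+\frac{|m|}R.
\end{equation}

Insert \eqref{eqn:C} and \eqref{eqn:K} in \eqref{eqn:EK}, and note that $\omega(g)h(px)=p^{-1/2}\omega(\ba(p^2)g)h(x)$. This gives the stated formula, with the theta functions attached to $(\alpha_l,h_j)$ and $(\alpha_l',h_j')$. By Lemma \ref{lem:theta}, the sum of the products of their norms is $\ll N(1+|m|/R)$, as required.
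\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:salie}]
Let $M=4|r|N$, which is prime to $p$. The area of $\Gamma'\backslash\Hh$ is $O(p^2)$, and $\I$ is this area times the mean of $\mathcal PE$. We compute the mean on the cover $(\Gamma(M)\cap\Gamma_0(p^2))\backslash G$. By Lemma \ref{lem:split},
$$\mathcal P(g)E(g)=p^{1/2}\sum_i(\phi_1\theta_i)(\ba(p^2)g)\,\overline{(\phi_2\theta_i')(g)}.$$
As products of two genuine functions, $\phi_1\theta_i$ and $\phi_2\theta_i'$ are functions on $\Gamma(M)\backslash G$. The first has mean zero by Lemma \ref{lem:theta}. Since $\phi_1$ and $\phi_2$ are bounded, we may integrate term by term, and Lemma \ref{lem:decay} yields
$$\I\ll p^{5/2}\cdot p^{-1+2\vartheta}\sum_i\|\theta_i\|_2\|\theta_i'\|_2\ll p^{3/2+2\vartheta}\Big(N+\frac{|r|}R\Big).$$
Together with Lemma \ref{lem:unfold}, this proves the proposition.
\end{proof}

\section{Conclusion of the proof of Theorem \ref{thm:main}}
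An integer $n$ is fundamental exactly when it lies in a certain set $\mathcal A$ of classes modulo $16$ and has no odd square factor greater than $1$. The sum in Theorem \ref{thm:main} is therefore
$$\sum_{a\ \mathrm{odd}}\mu(a)\sum_{\substack{n\in\mathcal A\\ a^2\mid n}}b(n)c_3(n)e(n\beta)V\Big(\frac nX\Big).$$

Let $A\ge1$. For $a\le A$ we detect the conditions on $n$ by additive characters modulo $16a^2$, whose coefficients have absolute sum $O(1)$. By Proposition \ref{prop:M}, these terms contribute
$$\ll X^{55/58+\epsilon}\sum_{a\le A}(a^2D)^{32/29}\ll D^2X^{55/58+\epsilon}A^{93/29}.$$

For $a>A$, write $n=n_0\ell^2$ with $n_0$ fundamental, so that $a\mid\ell$. Let $\Lambda$ now denote the largest of the three functions attached to the forms by Lemma \ref{lem:size}. By \eqref{eqn:hecke},
$$|b(n)c_3(n)|\ll\ell^\epsilon\Lambda(\ell)^3|c_1(n_0)c_2(n_0)c_3(n_0)|.$$
Lemma \ref{lem:size} and H\"older's inequality bound the contribution of these terms by
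\begin{equation}\label{eqn:tail}
\ll X^{1+\epsilon}\sum_{\ell>A}\frac{\Lambda(\ell)^3}{\ell^2}\ll\frac{X^{1+\epsilon}}{A^{1-\epsilon}}.
\end{equation}
The choice $A=X^{3/244}$ proves Theorem \ref{thm:main}. \qed

\begin{rem}\label{rem:sobolev}
Apart from trivial estimates, the weight $V$ entered only through the bounds for the right derivatives of $\phi$ of order at most $10$. For $V$ supported in a fixed compact set, the implied constant in Theorem \ref{thm:main} is thus $O(\|V\|_{C^J})$ for an absolute constant $J$.
\end{rem}

\section{Sharp cutoffs and Weyl sums}
\begin{proof}[Proof of Corollary \ref{cor:sharp}]
Approximate the indicator function of $[1,2]$, or of $[-2,-1]$, by a smooth function $V$ which differs from it only on intervals of length $X^{-\eta}$, with $\|V\|_{C^J}\ll X^{J\eta}$. By H\"older's inequality and Lemma \ref{lem:size}, this changes the sum by $O(X^{1-\eta/4+\epsilon})$. Theorem \ref{thm:main} and Remark \ref{rem:sobolev}, with $\eta$ a small absolute constant, give the first bound after a dyadic decomposition.

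For the sum over all $n$, write $n=n_0\ell^2$ with $n_0$ fundamental. As in \eqref{eqn:tail}, the terms with $\ell>X^\eta$ contribute $O(X^{1-\eta+\epsilon})$. For each smaller $\ell$, \eqref{eqn:hecke} expresses the summand as $c_1(n_0)c_2(n_0)c_3(n_0)$ times a function of $n_0$ modulo $8\ell$ of size at most $\Lambda(\ell)^3$. We expand this function in additive characters and argue as before. The loss is $X^{O(\eta)}$, so the second bound follows for small $\eta$.

For the last assertion it suffices to show that $\sumb_{|n|\le X}|c(n)|^3\gg X$. The Rankin--Selberg method gives $\sum_{|n|\le X}c(n)^2\asymp X$. By the upper bound here and Lemma \ref{lem:size}, the terms $n=n_0\ell^2$ with $\ell>L$ contribute $O(XL^{-1/2})$. Fixing $L$ large and using \eqref{eqn:hecke} for $\ell\le L$, we deduce that $\sumb_{|n|\le X}c(n)^2\gg X$. H\"older's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:weyl}]
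If $f$ is odd, then $\mu_d(f)=0$ for every $d$. If $f$ is even, we use the formula of Katok and Sarnak \cite{KaS}, in the form given in \cite{DIT}. It provides an eigenform of weight $\frac12$ with Shimura lift $f$ such that $\mu_d(f)=C_\pm(f)c(d)$, where $C_\pm(f)$ depends only on $f$ and the sign of $d$. The result now follows from Corollary \ref{cor:sharp}.
\end{proof}

\end{document}
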